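\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\proofname}{\textup{\textbf{Proof}}}
\renewcommand{\refname}{\centering\normalsize REFERENCES}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On controllers of prime ideals in group algebras of lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\it\small
Let $k\Gamma$ be the group algebra of a group $\Gamma$ over a field $k$. A subgroup $Z$ controls an ideal $P$ of $k\Gamma$ if $P=(P\cap kZ)k\Gamma$. The classical control theorems for prime ideals concern soluble groups of finite rank and depend on their abelian normal subgroups. We consider irreducible lattices, cocompact or not, in semisimple Lie groups of real rank at least two, for example $SL_n(\mathbb Z)$ with $n\ge3$. We prove that if the Lie group has trivial centre then, over any field, every nonzero two-sided ideal of $k\Gamma$ has finite codimension. This extends the Margulis normal subgroup theorem from normal subgroups to arbitrary ideals. When the centre is finite, it controls every prime ideal of infinite codimension and, in positive characteristic, every faithful prime ideal. The proof attaches to a nonzero ideal a length function on $\Gamma$ and shows, by methods of ergodic theory, that this function grows sublinearly.}
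\end{abstract}

\section*{Introduction}

Let $k$ be a field, let $\Gamma$ be a group and let $I$ be an ideal of $k\Gamma$; all ideals in this paper are two-sided. Put $I^\dagger=\Gamma\cap(1+I)$. The ideal $I$ is called faithful if $I^\dagger=1$, and it is controlled by a subgroup $Z$ if
\begin{equation}
I=(I\cap kZ)k\Gamma .
\end{equation}
The smallest such subgroup is the controller of $I$.

The purpose of a control theorem is to show that a group algebra has no prime ideals except those which come from normal subgroups and from almost central elements. Zalesskii \cite{Z} obtained such a theorem for finitely generated torsion-free nilpotent groups. Roseblade \cite{Ro} did so for orbitally sound polycyclic groups, using a theorem on invariant prime ideals in group algebras of abelian groups \cite[theorem D]{Ro}, which in turn rests on work of Bergman \cite{Be}. Brookes \cite[theorem A]{Br} stated an extension of this theorem to abelian groups of finite rank. Tushev \cite{Tu}, whose paper is our starting point, reports that the extension fails in positive characteristic and proves it in characteristic zero. All these arguments need an infinite abelian normal subgroup. Some hypothesis is certainly necessary, since every algebra generated by units is a quotient of the group algebra of a free group.

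We prove a control theorem for a class of groups with no infinite abelian normal subgroups. From now on, $G$ is a connected semisimple Lie group with trivial centre, without compact factors and of real rank at least two, and $\Gamma$ is an irreducible lattice in $G$. Irreducibility means that $\Gamma$ has dense image in $G/N$ for each closed normal subgroup $N\ne1$. The main result (theorem \ref{main}) states that

\begin{quote}
{\it for any field $k$, every nonzero ideal of $k\Gamma$ has finite codimension.}
\end{quote}

For the kernel of a map $k\Gamma\to k(\Gamma/N)$ this is the normal subgroup theorem of Margulis \cite[Chap. IV]{M}, which we do not use. The passage from normal subgroups to ideals is not formal: all proper quotients of the Grigorchuk group are finite, but its complex group algebra has proper quotients of infinite dimension \cite{GMR}. The closest earlier result known to us is due to Boutonnet and Houdayer \cite{BH}. They show that, if all simple factors of $G$ have rank at least two, then every weakly mixing unitary representation of $\Gamma$ weakly contains the regular one, and so has zero annihilator in $\mathbb C\Gamma$. Their method depends on positivity and gives no information about non-unitary modules or other fields. As far as we know, theorem \ref{main} is new even for $\mathbb C\,SL_3(\mathbb Z)$.

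The main idea is as follows. Filter $k\Gamma/I$ by word length and let $\ell(\gamma)$ be the degree of the image of $\gamma$. If $F$ is the support of a nonzero element of $I$ then the maximum of $\ell$ on each two-sided translate of $F$ is attained at least twice. This is the observation on which Bergman \cite{Be} based his study of abelian groups. It allows us to rewrite a typical long element of $\Gamma$ at a positive proportion of places, so that $\ell$ does not decrease while the element becomes shorter in $G$. The new element need not be typical. However, in higher rank one can go around the rewritten part inside a flat, and so bound its degree as if it were typical. It follows that $\ell$ grows sublinearly, and then the filtration is finite.

In section 1 we derive some estimates for random walks on $\Gamma\backslash G$ from exponential mixing. One of them is the expander walk estimate of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}.

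In section 2 we study the drift of an arbitrary length function on $\Gamma$. The most important statement is proposition \ref{detour}, which provides the path in a flat mentioned above. It implies that a length function of zero drift is sublinear (theorem \ref{sublinear}). This is the counterpart for length functions of a theorem of Brown, Fisher and Hurtado on derivative cocycles \cite[theorem D]{BFH}. Our proof is different from theirs. It uses a random flat, a device which Leuzinger and Young \cite{LY} applied to filling functions.

In section 3 we carry out the rewriting (theorem \ref{relation}). In section 4 we prove the main result and apply it to controllers (theorem \ref{control}). In particular, in positive characteristic every faithful prime ideal in the group algebra of a central extension of $\Gamma$ is controlled by the centre, exactly as in the theorem of Zalesskii.

\section{Random walks on the space $\Gamma\backslash G$.}

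Fix a Cartan involution $\theta$ of the Lie algebra $\fg$ of $G$. Let $K$ be the corresponding maximal compact subgroup, let $\fa$ be a Cartan subspace and let $\fa^+$ be a closed Weyl chamber. Put $A=\exp\fa$, let $M$ be the centralizer of $A$ in $K$, and let $N^+$ and $N^-$ be the unipotent subgroups given by the positive and the negative roots. For $z=m\exp v\in MA$ put $\log z=v$. The product map is a diffeomorphism of $N^-\times MA\times N^+$ onto a dense open set $\Omega\subseteq G$. The group $G$ is the identity component of the group of real points of a connected algebraic group, and the three components of $g\in\Omega$ are rational functions of $g$.

Let $d$ be the left-invariant Riemannian distance on $G$ defined by $\theta$ and the Killing form. Put $|g|=d(1,g)$ and $U_r=\{g:|g|<r\}$. Then $|\exp v|=|v|$ for $v\in\fa$, and $|g^{-1}hg|\le\|\mathrm{Ad}\,g^{-1}\|\,|h|$. Let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$. The group $G$ acts on $L^2(X)$ by $(\pi(g)f)(x)=f(xg)$, and $L^2_0$ denotes the space of functions with zero integral. We use the following known facts.

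\medskip
(A) The group $\Gamma$ is finitely generated, and the word length of $\gamma\in\Gamma$ lies between two fixed positive multiples of $|\gamma|$ (see \cite{LMR}).

(B) The group $\Gamma$ meets each proper normal subgroup of $G$ trivially \cite[corollary 5.21]{Ra}. Being Zariski dense in $G$, it has a nonabelian free subgroup \cite{Ti}.

(C) There are $C,\sigma>0$ and an integer $l$ such that
$$|\langle\pi(g)f,f'\rangle|\le Ce^{-\sigma|g|}\|f\|_{(l)}\|f'\|_{(l)}$$
for all $g\in G$ and all smooth vectors $f,f'\in L^2_0$, where $\|\cdot\|_{(l)}$ is the $L^2$-Sobolev norm of order $l$. This follows, by \cite[\S 3]{KM}, from the strong spectral gap, which holds for all our $G$ and $\Gamma$ (see the introduction of \cite{KS}). In particular, $\exp v$ acts ergodically on $X$ for $0\ne v\in\fa$.
\medskip

Let $\alpha$ be a simple root and let $\xi\in\fa$ be the unit vector orthogonal to $\ker\alpha$ with $\alpha(\xi)>0$. If $Y$ is a nonzero root vector for $\alpha$ then $Y,\theta Y,\xi$ span a copy of $\mathfrak{sl}_2(\mathbb R)$. The corresponding connected subgroup $H_\alpha$ is closed, has finite centre and commutes with $\exp(\ker\alpha)$.

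In this section $H$ denotes either $G$ or $H_\alpha$, and $K_H$, $\fa_H$, $A_H$, $M_H$, $N_H^\pm$ are the objects defined above for the group $H$. For $H=H_\alpha$ we have $\fa_H=\mathbb R\xi$. We say that an assertion holds for all \emph{deep} $a\in A_H$ if it holds for $a=\exp b$ whenever all positive roots of $H$ are sufficiently large on $b$. Let $\Pi$ be the orthogonal projection onto the $K_H$-invariant functions and let $\rho_H(a)$ be the norm of $\Pi\pi(a)\Pi$ on $L^2_0$.

\begin{lemma}\label{mixing}
(i) There is a constant $C'$ such that, for all Borel sets $E,E'\subseteq X$, all $g\in G$ and $0<r\le1$,
$$\mu(E\cap E'g^{-1})\le\mu(EU_r)\,\mu(E'U_r)+C'r^{-2l}e^{-\sigma|g|}.$$
(ii) $\rho_H(a)\to0$ as $a\to\infty$ in $A_H$.
\end{lemma}

\begin{proof}
(i) Take a smooth probability density $\chi$ supported in $U_{r/2}$ whose derivatives of order at most $l$ have $L^1$-norm $O(r^{-l})$. The function $f=\pi(\chi)1_{EU_{r/2}}$ satisfies $1_E\le f\le1_{EU_r}$ and $\|f\|_{(l)}=O(r^{-l})$. Define $f'$ in the same way from $E'$. It remains to subtract from $f$ and $f'$ their integrals and to apply (C).

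(ii) The volume of balls in $H$ grows at most exponentially. So, by (C), there is $q<\infty$ such that the matrix coefficients of a dense set of vectors of $L^2_0$ belong to $L^q(H)$. By \cite{CHH}, this implies that for some integer $j$ we have $|\langle\pi(h)f,f'\rangle|\le\Xi(h)^{1/j}\|f\|\|f'\|$ for all $K_H$-invariant $f,f'\in L_0^2$. Here $\Xi$ is the Harish-Chandra function of $H$, which tends to zero at infinity.
\end{proof}

\begin{lemma}\label{straight}
Let $V^-\subseteq N_H^-$ and $V^0\subseteq M_HA_H$ be compact sets containing $1$. Then there is a compact set $Q_0\subseteq N_H^-$ such that
$$u_1z_1a\,u_2z_2a\cdots u_nz_na\in Q_0\,z_1\cdots z_n\,a^n$$
for all deep $a\in A_H$, all $n\ge0$ and all $u_j\in V^-$, $z_j\in V^0$.
\end{lemma}

\begin{proof}
Let $W$ be a compact neighbourhood of $1$ in $N_H^-$ and put $Q_0=V^-W$. If $a$ is deep then $(za)Q_0(za)^{-1}\subseteq W$ for all $z\in V^0$. Hence $V^-zaQ_0\subseteq Q_0za$. As $a$ commutes with $V^0$, the assertion follows by induction on $n$.
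\end{proof}

\begin{lemma}\label{walk}
Let $a=\exp b\in A_H$. Let $x\in X$ and $\kappa_0,\kappa_1,\ldots\in K_H$ be independent random elements, distributed according to $\mu$ and to the Haar measure of $K_H$. Put $h_j=\kappa_0a\kappa_1\cdots a\kappa_j$. Then:

(i) for any Borel set $E\subseteq X$ and any $r>0$, the probability that $xh_j\in E$ for at least $r$ of the indices $0\le j<n$ is at most $2^n(\mu(E)+\rho_H(a))^{r/2}$;

(ii) there are $\delta>0$ and a compact set $Q\subseteq H$, depending only on $H$, with the following property. For all deep $a$ and all $n$ there is an event $\mathcal E_n$ on which
\begin{equation}\label{shadow}
h_j\in u\exp(v_j)Q,\qquad v_j\in\fa_H,\quad |v_j-jb|\le j\qquad(0\le j\le n),
\end{equation}
where $u\in Q$ is a random element which does not depend on $j$. Moreover, for any Borel set $Y\subseteq X$, the probability that $\mathcal E_n$ occurs and $xu\in Y$ is $\delta^n\mu(Y)$.
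\end{lemma}

\begin{proof}
(i) We may assume that $\eta=\mu(E)+\rho_H(a)\le1$. The points $xh_j$ form a stationary Markov chain with transition operator $T=\pi(a)\Pi$. If $i\ge2$ then $T^i$ has norm at most $\rho_H(a)$ on $L^2_0$, and hence $1_ET^i1_E$ has norm at most $\eta$ on $L^2(X)$. So, for indices $j_1<\dots<j_s$ of the same parity, the probability that all the points $xh_{j_i}$ lie in $E$ is
$$\langle1_E,\,T^{j_2-j_1}1_E\cdots T^{j_s-j_{s-1}}1_E\rangle\le\eta^s .$$
Among any $r$ indices at least $r/2$ have the same parity, and there are $2^n$ sets of indices.

(ii) Choose compact neighbourhoods $V^-,V^0,V^+$ of $1$ in $N_H^-$, $M_HA_H$, $N_H^+$ such that $|\log z|\le1$ on $V^0$. Choose compact neighbourhoods $W$ of $1$ in $N^+_H$ and $U$ of $1$ in $K_H$ such that $WU\subseteq V^-V^0V^+$. Let $\delta$ be the measure of $U$ and let $\mathcal E_n$ be the event that $\kappa_0,\dots,\kappa_{n-1}\in U$.

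If $a$ is deep then $a^{-1}V^+a\subseteq W$. So on $\mathcal E_n$, starting from $w_0=1$, we can write successively $w_{j-1}\kappa_{j-1}a=u_jz_jaw_j$ with $u_j\in V^-$, $z_j\in V^0$ and $w_j\in W$. Then $h_j=g_jw_j\kappa_j$, where $g_j=u_1z_1a\cdots u_jz_ja$. Put $y_j=z_1\cdots z_ja^j$. By lemma \ref{straight}, $g_n=uy_n$ and $g_j^{-1}g_n=q_jy_j^{-1}y_n$ with $u,q_j\in Q_0$. Hence $g_j=uy_jq_j^{-1}$, and (\ref{shadow}) holds with $v_j=\log y_j$ and $Q=Q_0\cup M_HQ_0^{-1}WK_H$. The last assertion holds because $u$ is a continuous function of $\kappa_0,\dots,\kappa_{n-1}$ and $\mu$ is invariant.
\end{proof}

\section{On the drift of length functions.}

A \emph{length function} is a map $\ell:\Gamma\to[0,\infty)$ such that $\ell(1)=0$ and $\ell(\gamma\gamma')\le\ell(\gamma)+\ell(\gamma')$. We do not require symmetry. It is \emph{sublinear} if $\ell(\gamma)/|\gamma|\to0$ as $|\gamma|\to\infty$. Fix a length function $\ell$. By (A), after multiplying $\ell$ by a positive constant we may assume that $\ell(\gamma)\le|\gamma|$.

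Let a step from $g\in G$ to $g'\in G$ cost $\ell(g^{-1}g')$ if both elements belong to $\Gamma$, and $d(g,g')$ otherwise. Let $D(g,g')$ be the infimum of the costs of finite sequences of steps leading from $g$ to $g'$. The function $D$ satisfies the triangle inequality, is invariant under left translations by $\Gamma$, and $0\le D\le d$. In particular, it is $1$-Lipschitz in each variable. The part of a sequence between two consecutive visits $\gamma,\gamma'$ to $\Gamma$ costs at least $\ell(\gamma^{-1}\gamma')$, and therefore
$$D(\gamma,\gamma')=\ell(\gamma^{-1}\gamma')\qquad(\gamma,\gamma'\in\Gamma).$$
For $x=\Gamma g$ put $c(x,h)=D(g,gh)$. Then $0\le c(x,h)\le|h|$ and
\begin{equation}\label{lip}
\begin{gathered}
c(x,hh')\le c(x,h)+c(xh,h'),\\
|c(xh',h)-c(x,h)|\le|h'|+|h^{-1}h'h|.
\end{gathered}
\end{equation}

The \emph{drift} of $\ell$ is the function
$$\lambda(v)=\lim_{t\to\infty}\frac1t\int_Xc(x,\exp tv)\,d\mu(x)\qquad(v\in\fa).$$
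By (\ref{lip}) and the invariance of $\mu$, the limit exists, and $\lambda$ is positively homogeneous, subadditive and invariant under the Weyl group. Also $0\le\lambda(v)\le|v|$. By Kingman's subadditive ergodic theorem,
\begin{equation}\label{kingman}
c(x,\exp tv)/t\to\lambda(v)\quad\text{in measure as }t\to\infty.
\end{equation}

\begin{lemma}\label{form}
There are a simple root $\alpha$, a vector $\zeta\in\ker\alpha$ on which all other simple roots are positive, and a linear form $\varphi$ on $\fa$ of norm at most $1$ such that:

(i) $\varphi(\zeta)=\lambda(\zeta)$, and $\varphi=0$ if and only if $\lambda=0$;

(ii) $\varphi\le\lambda$ on the half-space $\alpha\ge0$;

(iii) $\lambda(L\zeta+v)-\varphi(L\zeta+v)\to0$ as $L\to\infty$, uniformly for $v$ in any bounded subset of this half-space.
\end{lemma}

\begin{proof}
If $\lambda=0$ we take $\varphi=0$ and any $\alpha$ and $\zeta$. Otherwise $\lambda$ is positive on some extreme ray of $\fa^+$. As the rank is at least two, this ray lies in a wall $\ker\alpha$. A convex function is differentiable almost everywhere, so there is a point $\zeta$ in the relative interior of $\fa^+\cap\ker\alpha$ at which the restriction of $\lambda$ to $\ker\alpha$ is positive and differentiable.

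Consider the directional derivative $\lambda'(v)=\lim_{L\to\infty}(\lambda(L\zeta+v)-L\lambda(\zeta))$. The functions under the limit are $1$-Lipschitz, so the convergence is uniform on bounded sets. The function $\lambda'$ is subadditive and positively homogeneous, it is linear on $\ker\alpha$, and $\lambda'\le\lambda$. Hence for $v\in\ker\alpha$ and $s\ge0$ we have
$$\lambda'(v+s\xi)\le\lambda'(v)+s\lambda'(\xi)\le\lambda'(v)+\lambda'(-v)+\lambda'(v+s\xi)=\lambda'(v+s\xi).$$
Thus, on the half-space $\alpha\ge0$ the function $\lambda'$ coincides with a linear form $\varphi$, and $\varphi(\zeta)=\lambda(\zeta)>0$.
\end{proof}

We fix such $\alpha$, $\zeta$ and $\varphi$. Note that $\zeta\ne0$. In the next lemma it is essential that $S_0$ does not depend on $T$.

\begin{lemma}\label{rows}
There is $S_0>0$ with the following property. Let $T\subset[0,\infty)$ be a finite nonempty set and put
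$$f_n(x)=\max_{t\in T}\big(c(x,\exp nt\zeta)-nt\lambda(\zeta)\big).$$
Let $\eps>0$ and let $R$ be a positive integer. Then, for all large $n$, the set
$$Y_n=\{x: f_n(x\exp ns\xi)>\eps n\text{ for all }s\in[0,RS_0]\}$$
has measure at most $e^{-Rn}$.
\end{lemma}

\begin{proof}
The group $H=H_\alpha$ commutes with $\exp nt\zeta$. So, by (\ref{lip}),
\begin{equation}\label{Hlip}
|f_n(xh)-f_n(x)|\le2|h|\qquad(h\in H).
\end{equation}
Let $\delta$ and $Q$ be given by lemma \ref{walk} for $H$. By lemma \ref{mixing}(ii), there is a deep element $a=\exp s_0\xi$ with $s_0\ge1$ and $\rho_H(a)<(\delta/6)^2$. Put $S_0=s_0+1$ and $E_n=\{f_n>\eps n/2\}$. By (\ref{kingman}), $\mu(E_n)+\rho_H(a)\le(\delta/6)^2$ for large $n$.

Consider the walk of lemma \ref{walk} with $Rn$ steps. Suppose that $\mathcal E_{Rn}$ occurs and $xu\in Y_n$. All the vectors $v_j$ lie in the segment $[0,RS_0n]\xi$. So (\ref{shadow}) and (\ref{Hlip}) show that, if $n$ is large, all the points $xh_j$ lie in $E_n$. Then lemma \ref{walk} gives $\delta^{Rn}\mu(Y_n)\le2^{Rn}(\delta/6)^{Rn}$, that is $\mu(Y_n)\le3^{-Rn}$.
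\end{proof}

\begin{lemma}\label{deviation}
Let $w$ be an interior point of $\fa^+$ and let $\eps>0$. Then there is $\beta>0$ such that $\mu\{x:c(x,\exp nw)>n(\lambda(w)+\eps)\}\le e^{-\beta n}$ for all large $n$.
\end{lemma}

\begin{proof}
We apply lemma \ref{walk} with $H=G$ and $a=\exp tw$, where $t$ is large. Put
\begin{align*}
E&=\{x:c(x,a)>t(\lambda(w)+\eps/4)\},\\
Y_m&=\{x:c(x,a^m)>mt(\lambda(w)+3\eps/4)\}.
\end{align*}
On the event $\mathcal E_m$, the triangle inequality and (\ref{shadow}) give
$$c(xu,a^m)\le|u|+c(x,h_m)+d(h_m,ua^m)\le\sum_{j<m}c(xh_j,a)+C_1m,$$
where $C_1$ depends only on $K$ and $Q$. We may assume that $C_1\le t\eps/4$. Each term of the sum is at most $t|w|$. So, if $xu\in Y_m$ then $xh_j\in E$ for at least $m\eps/(4|w|)$ indices $j<m$. By lemma \ref{walk},
$$\mu(Y_m)\le(2/\delta)^m\big(\mu(E)+\rho_G(a)\big)^{m\eps/(8|w|)}.$$
By (\ref{kingman}) and lemma \ref{mixing}(ii), we can fix $t$ so large that the right side is at most $e^{-m}$. If $n$ is large and $m=\lfloor n/t\rfloor$ then the set in the statement is contained in $Y_m$.
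\end{proof}

\begin{lemma}\label{columns}
Let $w$ be an interior point of $\fa^+$ and let $\eps,R>0$. Then there is a finite nonempty set $T\subset[0,\infty)$ such that, for all large $n$, the set
$$E_n(T,\eps)=\{x:c(x\exp nt\zeta,\exp nw)>n(\lambda(w)+\eps)\text{ for all }t\in T\}$$
has measure at most $e^{-Rn}$.
\end{lemma}

\begin{proof}
Let $\beta$ be given by lemma \ref{deviation} for $\eps/2$. It is sufficient to construct finite sets $T_q$, $q\ge1$, such that $\mu(E_n(T_q,\eps'))=O(e^{-q\beta n})$ for each $\eps'>\eps/2$. Put $T_1=\{0\}$ and suppose that $T_q\supseteq T_1$ is constructed.

By (\ref{lip}), there is $B>0$ such that replacing $x$ by $xh$ changes each of the numbers $c(x\exp nt\zeta,\exp nw)$, $t\in T_q$, by at most $e^{Bn}|h|$. Put $r=e^{-Bn}$. If $\eps'>\eps''>\eps/2$ and $n$ is large then $E_n(T_q,\eps')U_r\subseteq E_n(T_q,\eps'')$, and the same holds for $T_1$. For $t>0$ we have
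$$E_n(T_q\cup\{t\},\eps')=E_n(T_q,\eps')\cap E_n(T_1,\eps')\exp(-nt\zeta).$$
By lemma \ref{mixing}(i), the measure of this set is at most
$$O(e^{-(q+1)\beta n})+C'e^{(2lB-\sigma t|\zeta|)n}.$$
So we can put $T_{q+1}=T_q\cup\{t\}$, where $\sigma t|\zeta|\ge2lB+(q+1)\beta$.
\end{proof}

For $g\in G$, a positive integer $n$ and $p,q\in\fa$ put
$$D_{g,n}(p,q)=\tfrac1nD(g\exp np,\,g\exp nq).$$
This function satisfies the triangle inequality and is $1$-Lipschitz in $p$ and in $q$. Let $\Sigma$ be a finite subset of $\fa$. We say that $g$ is \emph{$(n,\eps)$-typical on $\Sigma$} if $|D_{g,n}(p,q)-\lambda(q-p)|\le\eps$ for all $p,q\in\Sigma$. We need two remarks on this notion.

\medskip
(T1) It depends only on the point $\Gamma g$. By (\ref{kingman}), the measure of the set of points which are not $(n,\eps)$-typical on $\Sigma$ tends to $0$ as $n\to\infty$.

(T2) Let $u$ range over a compact subset of $N^+M$ and let $p$ range over $\fa^+$. Then the distances $d(g\exp p,gu\exp p)=|\exp(-p)u\exp p|$ are bounded. So, if $n$ is large and $g$ is $(n,\eps/2)$-typical on $\Sigma\subset\fa^+$, then $gu$ is $(n,\eps)$-typical on $\Sigma$. The same holds for $N^-M$ and $-\fa^+$.

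\begin{proposition}\label{detour}
Let $\Delta$ be a nonempty compact subset of $\fa^+$, let $R$ be a positive integer and let $\eps>0$. Then there are finite sets $\Sigma^\pm\subset\pm\fa^+$ containing $0$, points $p^\pm\in\Sigma^\pm$ and open sets $B_n\subseteq X$ with $\mu(B_n)=O(e^{-Rn})$ which have the following property. Suppose that $\omega\in\Delta$, $\Gamma g\notin B_n$, the element $g$ is $(n,\eps)$-typical on $\Sigma^+$ and the element $g\exp(-n\omega)$ is $(n,\eps)$-typical on $\Sigma^-$. Then
$$D_{g,n}(p^--\omega,\,p^+)\le\varphi(p^+-p^-+\omega)+10\eps .$$
\end{proposition}

\begin{proof}
Put $S=1+RS_0$ and choose finite $\eps$-dense subsets $\Delta_0\subseteq\Delta$ and $J\subset[1,S]$. By lemma \ref{form}, there is $L>0$ such that $L\zeta+s\xi$ is an interior point of $\fa^+$ for all $s\in[1,S]$ and
\begin{equation}\label{almostlinear}
\lambda(L\zeta+v)\le\varphi(L\zeta+v)+\eps\quad\text{for all }v\in(\Delta\cup\{0\})+[0,S]\xi .
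\end{equation}
Put $w(\omega_0,s)=\omega_0+L\zeta+s\xi$. Let $T$ be the union of the sets given by lemma \ref{columns} for the vectors $w(\omega_0,s)$ with $\omega_0\in\Delta_0$ and $s\in J$. Let $f_n$ be the functions of lemma \ref{rows} for this set $T$. Put
\begin{align*}
p^-&=-2L\zeta-S\xi,&\Sigma^-&=\{0,p^-\}\cup\{-L\zeta-s\xi:s\in J\},\\
p^+&=(\max T)\zeta,&\Sigma^+&=\{0\}\cup T\zeta .
\end{align*}
Let $B_n$ be the set of points $x$ which satisfy at least one of the following conditions:

(a) for some $\omega_0\in\Delta_0$ we have $f_n(x\exp(-nw(\omega_0,s)))>\eps n$ for all $s\in[1,S]$;

(b) for some $w=w(\omega_0,s)$ with $\omega_0\in\Delta_0$ and $s\in J$ we have
$$c(x\exp n(t\zeta-w),\exp nw)>n(\lambda(w)+\eps)\quad\text{for all }t\in T.$$
The set $B_n$ is open. By lemmas \ref{rows} and \ref{columns} and the invariance of $\mu$, its measure is $O(e^{-Rn})$.

Now let $\omega$ and $x=\Gamma g$ be as in the statement. Choose $\omega_0\in\Delta_0$ with $|\omega-\omega_0|\le\eps$. As (a) fails, it follows from (\ref{Hlip}) that there is $s\in J$ such that the vector $w=w(\omega_0,s)$ satisfies $f_n(x\exp(-nw))\le3\eps n$. As (b) fails, there is $t\in T$ such that $D_{g,n}(t\zeta-w,t\zeta)\le\lambda(w)+\eps$. We go from $p^--\omega$ to $p^+$ through the points $-w$, $t\zeta-w$ and $t\zeta$. Using (\ref{almostlinear}) and the equation $\lambda(\zeta)=\varphi(\zeta)$, we obtain
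\begin{align*}
D_{g,n}(p^--\omega,-w)&\le\varphi(L\zeta+(S-s)\xi)+3\eps,\\
D_{g,n}(-w,t\zeta-w)&\le\varphi(t\zeta)+3\eps,\\
D_{g,n}(t\zeta-w,t\zeta)&\le\varphi(w)+2\eps,\\
D_{g,n}(t\zeta,p^+)&\le\varphi(p^+-t\zeta)+\eps .
\end{align*}
In the first line we have moved $-w$ to the point $-L\zeta-s\xi-\omega$, at distance at most $\eps$, and used typicality on $\Sigma^-$. In the last line we have used typicality on $\Sigma^+$. The sum of the right sides is $\varphi(p^+-p^-+\omega_0)+9\eps$, and the assertion follows.
\end{proof}

\begin{theorem}\label{sublinear}
A length function on $\Gamma$ whose drift is zero is sublinear.
\end{theorem}

\begin{proof}
In this case $\varphi=0$. Put $\Delta=\{\omega\in\fa^+:|\omega|\le1\}$. By the Cartan decomposition, any $\gamma\in\Gamma$ has the form $\gamma=\kappa a\kappa'$, where $\kappa,\kappa'\in K$, $a=\exp n\omega$, $\omega\in\Delta$ and $n=|\gamma|+O(1)$ is a positive integer. All estimates below are uniform in $\gamma$.

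Fix compact neighbourhoods of $1$ in $N^+$, $MA$ and $N^-$. Let $u^+,z,u^-$ be independent random elements of these neighbourhoods, uniformly distributed with respect to the Haar measures. Put $g=\kappa u^+azu^-$. The elements
\begin{equation}\label{ends}
\gamma^{-1}g=\kappa'^{-1}(a^{-1}u^+a)zu^-,\qquad ga^{-1}=\kappa u^+z(au^-a^{-1})
\end{equation}
lie in a fixed compact set.

Note that if a random element of a fixed compact subset of $G$ has density at most $y$ then its image in $X$ has density $O(y)$. The density of $a^{-1}u^+a$ on $N^+$ is $O(e^{R_0n})$, where $R_0$ depends only on $G$. The product map $N^+\times MA\times N^-\to G$ is a diffeomorphism onto an open set. Hence the point $\Gamma g=\Gamma\gamma^{-1}g$ has density $O(e^{R_0n})$. Apply proposition \ref{detour} with an integer $R>R_0$ and an arbitrary $\eps>0$. Then $\Gamma g\notin B_n$ with probability tending to $1$ as $n\to\infty$.

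Let $u'$ be an independent copy of $u^+$. The element $zu^-u'$ has a bounded density with compact support in $G$. So, by (\ref{ends}), the point $\Gamma gu'$ has a uniformly bounded density for each fixed value of $u^+$. By (T1) and (T2), $g$ is $(n,\eps)$-typical on $\Sigma^+$ with probability tending to $1$. Similarly, the point $\Gamma\kappa u^+zu^-$ has a bounded density, and $ga^{-1}$ is obtained from $\kappa u^+zu^-$ by right multiplication by an element of a fixed compact subset of $N^-$. Hence $ga^{-1}$ is $(n,\eps)$-typical on $\Sigma^-$ with probability tending to $1$.

Thus, if $n$ is large then some value of $g$ meets all the conditions of proposition \ref{detour}. As $\lambda=0$, for this value we have
$$D_{g,n}(-\omega,0)\le D_{g,n}(-\omega,p^--\omega)+D_{g,n}(p^--\omega,p^+)+D_{g,n}(p^+,0)\le12\eps .$$
By (\ref{ends}), $\ell(\gamma)=D(1,\gamma)\le D(ga^{-1},g)+O(1)\le12\eps n+O(1)$.
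\end{proof}

\section{Length functions which satisfy a relation.}

Let $F$ be a finite subset of $\Gamma$ with at least two elements. We say that a length function $\ell$ \emph{satisfies the relation $F$} if, for all $\gamma',\gamma''\in\Gamma$, the maximum of $\ell$ on the set $\gamma'F\gamma''$ is attained at least twice. In this section we show that such a function is sublinear.

For a linear form $\varphi$ on $\fa$ we define a function $\Phi$ on $\Omega$ by
$$\Phi(u^-zu^+)=\varphi(\log z)\qquad(u^\pm\in N^\pm,\ z\in MA).$$
The first lemma selects a leading element of $F$.

\begin{lemma}\label{leading}
If $\varphi\ne0$ then there are $\gamma_0\in F$ and $o\in G$ such that $o^{-1}\gamma o\in\Omega$ and $\Phi(o^{-1}\gamma o)<0$ for each $\gamma\in F\gamma_0^{-1}$ other than $1$.
\end{lemma}

\begin{proof}
If $\nu$ is a root and $z\in MA$ then $\log|\det(\mathrm{Ad}\,z|_{\fg_\nu})|=\nu(\log z)\dim\fg_\nu$. So $\Phi$ is a linear combination of logarithms of absolute values of rational functions. For $h\in G$ put $\Phi_h(g,g')=\Phi(ghg')$. Then $d\Phi_h$ is a rational differential form on $G\times G$, and hence it is determined by its restriction to any nonempty open set.

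The equivalence relation $d\Phi_h=d\Phi_{h'}$ on $G$ is invariant under left and right translations. So its classes are the cosets of a normal subgroup $N$. Suppose that $N=G$. Then, for $h$ near $1$, the function $\Phi_h-\Phi_1$ is constant on a fixed neighbourhood of $(1,1)$. Hence $\Phi(gh)=\Phi(g)+\Phi(h)$ for $g,h$ near $1$, and the differential of $\Phi$ at $1$ vanishes on $[\fg,\fg]=\fg$. This is impossible, because its restriction to $\fa$ is $\varphi$. So $N\ne G$ and, by (B), $N\cap\Gamma=1$.

Therefore no two of the functions $\Phi_\gamma$, $\gamma\in F$, coincide on a nonempty open set. Hence there is a point $(g,g')$ at which they are all defined and take distinct values. Let $\gamma_0$ give the largest value. Write $g\gamma_0g'=u^-zu^+$ and put $o=g^{-1}u^-$. For $\gamma\in F$ we have
$$g\gamma g'=u^-(o^{-1}\gamma\gamma_0^{-1}o)zu^+.$$
So $o^{-1}\gamma\gamma_0^{-1}o\in\Omega$, and the value of $\Phi$ at this element is $\Phi_\gamma(g,g')-\Phi_{\gamma_0}(g,g')$, which is negative for $\gamma\ne\gamma_0$.
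\end{proof}

\begin{lemma}\label{diffeo}
Let $\gamma\in G$. On the open set of elements $g$ such that $g^{-1}\gamma g=u^-zu^+\in\Omega$, the map
$$\psi_\gamma(g)=gu^-z=\gamma g(u^+)^{-1}$$
is a diffeomorphism onto an open subset of $G$.
\end{lemma}

\begin{proof}
If $g'=\psi_\gamma(g)$ then $g'^{-1}\gamma^{-1}g'=(u^-z)^{-1}(u^+)^{-1}$. This is an element of $\Omega$ whose component in $N^+$ is $(u^+)^{-1}$. So $g=\gamma^{-1}g'u^+$ is a smooth function of $g'$, and $\psi_\gamma$ has a smooth left inverse.
\end{proof}

\begin{theorem}\label{relation}
A length function $\ell$ on $\Gamma$ which satisfies a relation $F$ is sublinear.
\end{theorem}

\begin{proof}
We normalize $\ell$ as in section 2. By theorem \ref{sublinear}, it is sufficient to show that $\lambda=0$. Suppose that $\lambda\ne0$. Then the form $\varphi$ of lemma \ref{form} is nonzero. Take $\gamma_0$ and $o$ from lemma \ref{leading} and put $F'=F\gamma_0^{-1}\setminus\{1\}$. Then
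\begin{equation}\label{ultra}
\ell(\gamma'\gamma'')\le\max_{\gamma\in F'}\ell(\gamma'\gamma\gamma'')\qquad(\gamma',\gamma''\in\Gamma).
\end{equation}

Choose $\beta>0$ and a closed ball $O$ about $o$ such that $O$ maps injectively into $X$ and, for all $g\in O$ and $\gamma\in F'$, we have $g^{-1}\gamma g=u^-zu^+\in\Omega$ with $\varphi(\log z)\le-\beta$. The elements $u^-$, $z$ and $(u^+)^{-1}$ which occur here lie in compact sets $V^-\subset N^-$, $V^0\subset MA$ and $V^+\subset N^+$ containing $1$. Choose a smaller ball $O'$ about $o$ and a compact neighbourhood $W$ of $1$ in $N^+$ such that $O'W\subseteq O$. Let $2\eta>0$ be the measure of the image of $O'$ in $X$. Finally, fix $a=\exp b$ so deep that lemma \ref{straight} applies to $V^-$ and $V^0$, that $a^{-1}WV^+a\subseteq W$, and that the convex hull $\Delta$ of $b+\log V^0$ is contained in $\fa^+$.

We call a sequence $g_0,\dots,g_n$ in $G$ a \emph{rewriting} if it obeys the following rule.
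\begin{itemize}
\item If $g_j\notin\Gamma O$ then $g_{j+1}=g_ja$.
\item If $g_j=\gamma'g$ with $\gamma'\in\Gamma$ and $g\in O$ then $g_{j+1}=\gamma'\psi_\gamma(g)a$ for some $\gamma\in F'$.
\end{itemize}
In both cases
\begin{equation}\label{step}
g_{j+1}=g_ju_j^-z_ja=\tau_jg_j(u_j^+)^{-1}a .
\end{equation}
Here $\tau_j=u_j^\pm=z_j=1$ in the first case, while in the second case $\tau_j=\gamma'\gamma\gamma'^{-1}$ and $u_j^-z_ju_j^+=g^{-1}\gamma g$. We establish three properties of rewritings.

First, we locate the end of a rewriting. Put $\sigma_j=\tau_{j-1}\cdots\tau_0\in\Gamma$. The second expression in (\ref{step}) gives, by induction,
\begin{equation}\label{future}
g_j\in\sigma_jg_0a^jW .
\end{equation}
The first expression and lemma \ref{straight} give
\begin{equation}\label{past}
g_n\exp(-n\omega)\in g_0Q_0M,\quad\text{where }\ \omega=b+\frac1n\sum_{j<n}\log z_j\in\Delta .
\end{equation}
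If $g_0a^j\in\Gamma O'$ then, by (\ref{future}), $g_j\in\Gamma O$. Hence
\begin{equation}\label{gain}
\varphi(\omega)\le\varphi(b)-\frac\beta n\,\big|\{j<n:g_0a^j\in\Gamma O'\}\big| .
\end{equation}

Second, for any $g_0\in G$ and $\gamma_-,\gamma_+\in\Gamma$ there is a rewriting $g_0,\dots,g_n$ such that
\begin{equation}\label{monotone}
\ell(\gamma_-^{-1}\gamma_+)\le\ell(\gamma_-^{-1}\sigma_n\gamma_+).
\end{equation}
Indeed, whenever $g_j=\gamma'g\in\Gamma O$, we apply (\ref{ultra}) to the product of $\gamma_-^{-1}\gamma'$ and $\gamma'^{-1}\sigma_j\gamma_+$. It gives $\gamma\in F'$ for which $\ell(\gamma_-^{-1}\sigma_j\gamma_+)\le\ell(\gamma_-^{-1}\sigma_{j+1}\gamma_+)$.

Third, rewritings seldom end in a very small set. For a Borel set $E\subseteq X$ let $E^*$ be the set of points $\Gamma g_0$ such that $\Gamma g_1\in E$ for some rewriting $g_0,g_1$. By lemma \ref{diffeo}, the Jacobians of the maps $\psi_\gamma$, $\gamma\in F'$, are bounded away from zero on $O$, and the sets $\psi_\gamma(O)$ are compact. Hence $\mu(E^*)\le e^{R_0}\mu(E)$ for a constant $R_0\ge0$. By induction, the points $\Gamma g_0$ such that $\Gamma g_n\in E$ for some rewriting $g_0,\dots,g_n$ form a set of measure at most $e^{R_0n}\mu(E)$.

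Now apply proposition \ref{detour} to $\Delta$, to an integer $R>R_0$ and to $\eps=\beta\eta/20$. Consider the following conditions on $g_0\in G$:

(a) no rewriting $g_0,\dots,g_n$ has $\Gamma g_n\in B_n$;

(b) $g_0a^j\in\Gamma O'$ for at least $\eta n$ indices $0\le j<n$;

(c) $g_0$ is $(n,\eps/2)$-typical on $\Sigma^-\cup(b+\Sigma^+)$;

(d) there are $\gamma_-,\gamma_+\in\Gamma$ at distance at most $\eps n$ from $g_0\exp np^-$ and from $g_0\exp n(b+p^+)$ respectively.

Each condition defines a subset of $X$ whose measure tends to $1$ as $n\to\infty$. For (a) this follows from the third property, for (b) from the ergodic theorem, for (c) from (T1), and for (d) from the invariance of $\mu$. So for each large $n$ there is $g_0$ which satisfies all four conditions. Take a rewriting which starts from $g_0$ and satisfies (\ref{monotone}).

As $b+p^+-p^-\in\fa^+$, it follows from (c), (d) and lemma \ref{form}(ii) that
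\begin{equation}\label{lower}
\ell(\gamma_-^{-1}\gamma_+)\ge n\varphi(p^+-p^-+b)-3\eps n .
\end{equation}

On the other hand, by (c), (\ref{future}), (\ref{past}) and (T2), the element $g_n$ is $(n,\eps)$-typical on $\Sigma^+$ and the element $g_n\exp(-n\omega)$ is $(n,\eps)$-typical on $\Sigma^-$. So, by (a), proposition \ref{detour} applies to $g_n$ and $\omega$. Together with (b) and (\ref{gain}), it gives
$$D\big(g_n\exp n(p^--\omega),\,g_n\exp np^+\big)\le n\varphi(p^+-p^-+b)-\beta\eta n+10\eps n .$$
By (\ref{past}) and (T2), the first argument of $D$ is at a bounded distance from $g_0\exp np^-$. By (\ref{future}) and (T2), the second is at a bounded distance from $\sigma_ng_0\exp n(b+p^+)$. Therefore, by (d),
\begin{equation}\label{upper}
\ell(\gamma_-^{-1}\sigma_n\gamma_+)\le n\varphi(p^+-p^-+b)-\beta\eta n+12\eps n+O(1).
\end{equation}
The inequalities (\ref{monotone}), (\ref{lower}) and (\ref{upper}) imply that $\beta\eta n\le15\eps n+O(1)$. As $\beta\eta=20\eps$, this is impossible for large $n$. Thus, $\lambda=0$.
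\end{proof}

The theorem does not extend to lattices in groups with $p$-adic factors. Let $\ell(\gamma)$ be the distance by which $\gamma\in PSL_2(\mathbb Z[1/2])$ moves the base vertex of the tree of $PSL_2(\mathbb Q_2)$. A subgroup $F\le PSL_2(\mathbb Z)$ of order $3$ permutes the three edges at this vertex cyclically. So $\ell(\gamma'\gamma\gamma'')=\ell(\gamma')+\ell(\gamma'')$ for at least two elements $\gamma\in F$. Thus, $\ell$ satisfies the relation $F$, although it is not sublinear. We make no claim about ideals in the group algebras of such lattices.

\section{Controllers of prime ideals in group algebras of lattices.}

A twisted group algebra of $\Gamma$ over a field $k$ is a $k$-algebra with a basis $\{\bar\gamma:\gamma\in\Gamma\}$ such that $\bar1=1$ and $\bar\gamma\,\overline{\gamma'}\in k^*\,\overline{\gamma\gamma'}$. The ordinary group algebra is a special case. The greater generality is needed for groups with nontrivial centre.

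\begin{theorem}\label{main}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with trivial centre, without compact factors and of real rank at least two. Let $k$ be any field and let $\Lambda$ be the group algebra, or a twisted group algebra, of $\Gamma$ over $k$. Then every nonzero ideal $I$ of $\Lambda$ has finite codimension.
\end{theorem}

\begin{proof}
We may assume that $I\ne\Lambda$. Fix a finite symmetric generating set of $\Gamma$. Let $\Lambda_j$ be the sum of $I$ and of the span of the elements $\bar\gamma$ with $\gamma$ of word length at most $j$. Then $\Lambda_i\Lambda_j\subseteq\Lambda_{i+j}$, and hence
$$\ell(\gamma)=\min\{j\ge0:\bar\gamma\in\Lambda_j\}$$
is a length function.

Let $F$ be the support of a nonzero element of $I$. As $I$ contains no units, $|F|\ge2$. For any $\gamma',\gamma''\in\Gamma$ the ideal $I$ contains an element with support $\gamma'F\gamma''$. So, modulo $I$, each basis element indexed by $\gamma'F\gamma''$ is a linear combination of the others. Hence the maximum of $\ell$ on this set is attained at least twice, that is, $\ell$ satisfies the relation $F$.

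By theorem \ref{relation} and (A), there is $j_0$ such that $\ell(\gamma)<j$ for each element $\gamma$ of word length $j>j_0$. Then $\Lambda_j=\Lambda_{j-1}$ for all $j>j_0$. Therefore $\Lambda=\Lambda_{j_0}$, and $\Lambda/I$ has finite dimension.
\end{proof}

\begin{corollary}\label{modules}
Let $\Gamma$ be as in theorem \ref{main} and let $k$ be a field. Then:

(i) every finitely generated $k\Gamma$-module of infinite dimension has zero annihilator; in particular, the operators of any infinite-dimensional irreducible representation of $\Gamma$ over $k$ are linearly independent;

(ii) $k\Gamma$ satisfies the ascending chain condition on ideals;

(iii) if $k$ has characteristic $p>0$ then $I^\dagger$ has finite index in $\Gamma$ for each nonzero ideal $I$ of $k\Gamma$, so the nonzero ideals of $k\Gamma$ are exactly the preimages of ideals in the group algebras of finite quotients of $\Gamma$.
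\end{corollary}

\begin{proof}
The assertions (i) and (ii) follow at once from the theorem.

(iii) The algebra $k\Gamma/I$ has some finite dimension $m$, so it satisfies the standard polynomial identity of degree $m+1$. By (B), $\Gamma$ has a free subgroup of rank $m+1$, and the standard polynomial in its free generators is a nonzero element of $\mathbb F_p\Gamma$. Hence $I\cap\mathbb F_p\Gamma\ne0$. By the theorem, applied over $\mathbb F_p$, the ring $\mathbb F_p\Gamma/(I\cap\mathbb F_p\Gamma)$ is finite. The group $\Gamma/I^\dagger$ embeds in its group of units.
\end{proof}

The last theorem applies, in particular, to $SL_n(\mathbb Z)$ with $n\ge3$, and to any irreducible lattice in a connected semisimple Lie group of real rank at least two with finite centre and no compact factors.

\begin{theorem}\label{control}
Let $E$ be a group with a central subgroup $Z$ such that $\Gamma=E/Z$ is a lattice as in theorem \ref{main}. Let $k$ be a field and let $P$ be a prime ideal of $kE$. Then:

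(i) either $Z$ controls $P$, or $kE/P$ embeds in a finite-dimensional algebra over the field of fractions $k'$ of the domain $kZ/(P\cap kZ)$;

(ii) if $Z$ is finite and $P$ has infinite codimension then $Z$ controls $P$;

(iii) if $k$ has positive characteristic and $P$ is faithful then $Z$ controls $P$.
\end{theorem}

\begin{proof}
(i) As $Z$ is central, the ideal $P_0=P\cap kZ$ of $kZ$ is prime. The ring $kE/P_0kE$ is a free $kZ/P_0$-module, with a basis given by a transversal to $Z$ in $E$. So it embeds in $\Lambda=k'\otimes_{kZ}kE$, which is a twisted group algebra of $\Gamma$ over $k'$. If $Z$ does not control $P$ then the image of $P$ generates a nonzero ideal of $\Lambda$. By theorem \ref{main}, the corresponding quotient $\Lambda'=k'\otimes_{kZ}(kE/P)$ has finite dimension over $k'$. Nonzero central elements of a prime ring are not zero divisors, and hence $kE/P$ embeds in $\Lambda'$.

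(ii) In this case $k'$ is a finite extension of $k$, and the assertion follows from (i).

(iii) Suppose that $Z$ does not control $P$. The group $E$ acts on $\Lambda'$ by conjugation, and $Z$ acts trivially. This gives a finite-dimensional representation of $\Gamma$ over $k'$, whose image is finite by corollary \ref{modules}(iii). As $P$ is faithful, $E$ embeds in the group of units of $\Lambda'$. Hence the centre of $E$ has finite index in $E$, which contradicts (B).
\end{proof}

In characteristic zero the second possibility in (i) does occur for faithful ideals. The kernel of the natural map $\mathbb Q\,SL_3(\mathbb Z)\to M_3(\mathbb Q)$ is a nonzero faithful prime ideal, while the centre of $SL_3(\mathbb Z)$ is trivial.

\begin{thebibliography}{99}

\bibitem{AKS} Ajtai, M.; Koml\'os, J.; Szemer\'edi, E. Deterministic simulation in LOGSPACE. Proc. 19th ACM Symposium on Theory of Computing, 1987, P. 132--140.

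\bibitem{Be} Bergman, G.M. The logarithmic limit-set of an algebraic variety. Trans. Amer. Math. Soc. 1971, V. 157, P. 459--469.

\bibitem{BH} Boutonnet, R.; Houdayer, C. Stationary characters on lattices of semisimple Lie groups. Publ. Math. IH\'ES 2021, V. 133, P. 1--46.

\bibitem{Br} Brookes, C.J.B. Ideals in group rings of soluble groups of finite rank. Math. Proc. Camb. Phil. Soc. 1985, V. 97, P. 27--49.

\bibitem{BFH} Brown, A.; Fisher, D.; Hurtado, S. Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles. arXiv:2105.14541.

\bibitem{CHH} Cowling, M.; Haagerup, U.; Howe, R. Almost $L^2$ matrix coefficients. J. Reine Angew. Math. 1988, V. 387, P. 97--110.

\bibitem{GMR} Grigorchuk, R.; Musat, M.; R{\o}rdam, M. Just-infinite $C^*$-algebras. Comment. Math. Helv. 2018, V. 93, P. 157--201.

\bibitem{KS} Kelmer, D.; Sarnak, P. Strong spectral gaps for compact quotients of products of $PSL(2,\mathbb R)$. J. Eur. Math. Soc. 2009, V. 11, P. 283--313.

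\bibitem{KM} Kleinbock, D.Y.; Margulis, G.A. Logarithm laws for flows on homogeneous spaces. Invent. Math. 1999, V. 138, P. 451--494.

\bibitem{LY} Leuzinger, E.; Young, R. Filling functions of arithmetic groups. Ann. of Math. 2021, V. 193, P. 733--792.

\bibitem{LMR} Lubotzky, A.; Mozes, S.; Raghunathan, M.S. The word and Riemannian metrics on lattices of semisimple groups. Publ. Math. IH\'ES 2000, V. 91, P. 5--53.

\bibitem{M} Margulis, G.A. Discrete subgroups of semisimple Lie groups. Berlin: Springer-Verlag; 1991.

\bibitem{Ra} Raghunathan, M.S. Discrete subgroups of Lie groups. New York: Springer-Verlag; 1972.

\bibitem{Ro} Roseblade, J.E. Prime ideals in group rings of polycyclic groups. Proc. London Math. Soc. 1978, V. 36, P. 385--447.

\bibitem{Ti} Tits, J. Free subgroups in linear groups. J. Algebra 1972, V. 20, P. 250--270.

\bibitem{Tu} Tushev, A.V. On controllers of prime ideals in group algebras of torsion-free abelian groups of finite rank. arXiv:math/0310125.

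\bibitem{Z} Zalesskii, A.E. Irreducible representations of finitely generated nilpotent torsion-free groups. Mat. Zametki 1971, V. 9, P. 199--210. (in Russian)

\end{thebibliography}

\end{document}
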